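# Large matrix algebras in positive characteristic have no finite basis of identities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be an infinite field of characteristic $p>0$. We prove that, for all sufficiently large $n$, the polynomial identities of $M_n(K)$ have no finite basis. This settles in the negative the finite basis problem for finite-dimensional associative algebras, in every positive characteristic. For the same $n$, the central polynomials of $M_n(K)$ are not finitely generated as a $T$-space, and the ring $M_n(\mathbb Z)$ has no finite basis of identities.

## 1. Introduction

Every associative algebra over a field of characteristic $0$ has a finite basis of identities (Kemer [12]). So does every finite associative ring (Kruse [14], L'vov [16]). In characteristic $p$, Belov [3], Grishin [11] and Shchigolev [18] constructed $T$-ideals that are not finitely generated. On the other hand, all $T$-ideals of a finitely generated free algebra are finitely generated (Belov [4]).

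These results leave the following question open.

> Does every finite-dimensional associative algebra over an infinite field of characteristic $p>0$ have a finite basis of identities?

Gonçalves, Krasilnikov and Sviridova [10] call this "one of the most interesting and long-standing open problems in the area". Their Problem 2 is the corresponding question for central polynomials. The question for identities is still recorded as open in 2026 in [1]; see also the survey [7].

For Lie algebras the answer is negative, by examples of Vaughan-Lee and Drensky (see [7]). For associative matrix algebras over an infinite field $K$ of characteristic $p$, Koshlukov [13] found a finite basis for $M_2(K)$ when $p>2$. Lopatin [15] proved that the identities of every $M_n(K)$ are finitely based if the coefficients of the characteristic polynomial are added as operations.

We answer both questions, and the counterexamples are the matrix algebras themselves.

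As in [10], a *$T$-space* is a subspace of the free unital algebra on countably many generators that is closed under all endomorphisms. A *central polynomial* is a polynomial all of whose values are central, so identities count as central polynomials.

**Theorem A.** *For every prime $p$ there is an integer $n_0(p)$ such that the following hold for all $n\ge n_0(p)$ and all infinite fields $K$ of characteristic $p$.*

1. *The $T$-ideal $\operatorname{Id}(M_n(K))$ of identities of $M_n(K)$ is not finitely generated.*
2. *The $T$-space of central polynomials of $M_n(K)$ is not finitely generated.*
3. *The ring $M_n(\mathbb Z)$ has no finite basis of identities.*

All three parts follow from one statement.

**Theorem B.** *For every prime $p$ there is $n_0(p)$ with the following property. Let $n\ge n_0(p)$ and let $K$ be an infinite field of characteristic $p$. Then no finite set of central polynomials of $M_n(K)$ generates a $T$-space containing the reductions modulo $p$ of all identities of the ring $M_n(\mathbb Z)$.*

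These reductions are identities of $M_n(K)$, which gives part 2. The $T$-ideal generated by $h_1,\dots,h_s$ is the $T$-space generated by the polynomials $yh_iy'$, where $y,y'$ are new variables. This gives parts 1 and 3.

Our $n_0(p)$ is computable but very large. We do not settle small $n$. In particular, we do not settle Drensky's conjecture that $M_2(K)$ is not finitely based in characteristic $2$ (see [7, 8]).

**Plan of the proof.**

- Section 2 gives finitely many linear conditions on tensors of noncommutative polynomials whose solutions cannot be generated using boundedly many variables.
- Section 3 rewrites these conditions as vanishing conditions on quiver representations of bounded weighted dimension.
- Section 4 encodes any finite system of such conditions as a single one. It exploits the absence of traces in ordinary identities.
- Sections 5 and 6 realize that single condition by identities of $M_n$.

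The obstruction in Section 2 comes from the non-finitely generated $T$-spaces of Grishin [11] and Shchigolev [19] and from the central polynomials of the Grassmann algebra [2, 5, 10]. We prove the version we need. The either-or edges in Section 4 are in the spirit of Papadimitriou's polygraphs [17]. The diagonalization of one variable in Section 5 goes back to Formanek [9]. Apart from textbook algebra, the only result used without proof is Zubkov's theorem, stated in §2.1.

**Notation.** Fix $p$ and $K$, and put
$$d=p^2,\qquad r=6d,\qquad F=K\langle x_1,x_2,\dots\rangle,\qquad F_{\mathbb Z}=\mathbb Z\langle x_1,x_2,\dots\rangle .$$
A *word substitution* sends each $x_i$ to a nonempty word. It acts on $F^{\otimes r}$ factor by factor. For $f=u_1\otimes\cdots\otimes u_r$ and $\tau\in S_r$, put $f^\tau=u_{\tau(1)}\otimes\cdots\otimes u_{\tau(r)}$, and extend linearly.

A *$D$-functional* on $F^{\otimes r}$ is a linear map of the form
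$$\mu(u_1\otimes\cdots\otimes u_r)=\prod_{s=1}^r v_s\,h_s(u_s)\,w_s, \tag{1}$$
where $h_s:F\to M_D(K)$ are homomorphisms, $v_s$ are rows and $w_s$ are columns. Write $f\equiv_D f'$ if all $D$-functionals agree on $f$ and $f'$. Equivalently, $f$ and $f'$ have the same image in $(F/\operatorname{Id}(M_D(K)))^{\otimes r}$. If $f\equiv_D0$, then $f$ vanishes on every tuple of matrices of size at most $D$.

## 2. Tensor equations that need unboundedly many variables

### 2.1. A test algebra

Let $\Lambda$ be the exterior algebra over $K$ on $\theta_1,\theta_2,\dots$. Let $\Lambda_0$ be its even part if $p>2$, and let $\Lambda_0=\Lambda$ if $p=2$. In both cases $\Lambda_0$ is commutative. Let $G$ be the $\Lambda_0$-algebra with generators $x_i$ and relations
$$x_ix_j=(1+\theta_i\theta_j)x_jx_i,\qquad x_i^{p+1}=0.$$
It is a truncated skew polynomial ring. The ordered monomials with all exponents at most $p$ form a $\Lambda_0$-basis.

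For a word $u$, put $\theta(u)=\sum_i(\deg_{x_i}u)\theta_i$. For linear forms $\theta,\theta'$, the expression $1+\theta\theta'$ turns sums in either argument into products. Hence, for words $u,v$,
$$uv=(1+\theta(u)\theta(v))\,vu. \tag{2}$$
It follows that a word substitution $x_i\mapsto w_i$ acts on $G$, with $\theta_i\mapsto\theta(w_i)$. Since $\theta(u)\theta(v)\theta(vu)=0$, it also follows that all commutators in $G$ are central.

The $d$-th power map on $G$ is additive. For $p>2$ this follows from Jacobson's formula, by which $(u+v)^p-u^p-v^p$ is a Lie polynomial of degree $p$. For $p=2$, squares are central and $[u,v]^2=[[u,uv],v]=0$, so
$$(u+v)^4=(u^2+v^2+[u,v])^2=u^4+v^4 .$$
Since $d>p$, we conclude that $u^d=0$ in $G$ for every $u\in F$ without constant term.

Regard $R=F/\operatorname{Id}(M_d(K))$ as the algebra of generic $d\times d$ matrices. Let $C$ be the algebra generated by the coefficients of the characteristic polynomials of the elements of $R$. Let $C_+$ be its part of positive degree, and put $T=CR$.

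**Theorem (Zubkov [20]; see [6, Corollary 2.3 and Remark 2.4]).** *The kernel of the natural surjection $F\to T/C_+T$ is the ideal generated by all $u^d$, where $u\in F$ has no constant term.*

We therefore have a homomorphism
$$\gamma:T\to G,\qquad \gamma(x_i)=x_i,\qquad\gamma(C_+)=0 .$$
It commutes with word substitutions, because they preserve $C_+$.

### 2.2. The equations

For any algebra $\mathcal A$, define linear maps $\varphi:\mathcal A^{\otimes6}\to\mathcal A$ and $\psi,\partial:\mathcal A^{\otimes 6}\to\mathcal A\otimes\mathcal A$ as follows, writing $uyv$ for $u\otimes v$:
$$\varphi(u_1\otimes\cdots\otimes u_6)=u_1\cdots u_6,\qquad
\psi(u_1\otimes\cdots\otimes u_6)=u_1\big[[u_2,u_3],u_4yu_5\big]u_6,$$
$$\partial\Theta=[\varphi(\Theta),y]-\psi(\Theta).$$
Put
$$q_m=\prod_{i=1}^m[x_{2i-1},x_{2i}]\,x_{2i-1}^{p-1}x_{2i}^{p-1}.$$

**Lemma 1.** *There is $\Theta_m\in F_{\mathbb Z}^{\otimes6}$ with $\varphi(\Theta_m)=q_m$ and $\partial\Theta_m=0$.*

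*Proof.* The quotient $M=F_{\mathbb Z}yF_{\mathbb Z}/\operatorname{im}\psi$ is an $F_{\mathbb Z}$-bimodule centralized by all commutators. Put $h=[x_1,x_2]$. The elements $hx_1=[x_1,x_2x_1]$ and $hx_2=[x_1x_2,x_2]$ are commutators. So $h[x_i,z]=[hx_i,z]=0$ for $i=1,2$ and all $z\in M$.

The formula $[uv,z]=[u,vz]+[v,zu]$ now gives $[hw,z]=h[w,z]=0$ for every word $w$ in $x_1,x_2$. The same argument applies to each factor of $q_m$, so $q_m$ centralizes $M$. Thus $[q_m,y]=\psi(\Theta')$ for some $\Theta'$. Take
$$\Theta_m=\Theta'+(q_m-\varphi(\Theta'))\otimes1^{\otimes5}.\qquad\square$$

Let $E$ be the space of columns of height $d$ over any field, with standard basis $e_1,\dots,e_d$. A permutation $\sigma$ acts on a tensor power of $E$ by moving the factor in position $s$ to position $\sigma(s)$. Put
$$\varepsilon=\sum_{\sigma\in S_d}\operatorname{sgn}(\sigma)\,e_{\sigma(1)}\otimes\cdots\otimes e_{\sigma(d)}=\sum_j\varepsilon_j\otimes e_j,\qquad \iota(u)=\sum_j\varepsilon_j\otimes ue_j .$$
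The map $\iota:\operatorname{End}E\to E^{\otimes d}$ is injective, and
$$(w^{\otimes(d-1)}\otimes u)\,\varepsilon=\iota(u\operatorname{adj}w). \tag{3}$$
For invertible $w$ this follows from $w^{\otimes d}\varepsilon=\det(w)\varepsilon$. It then holds for all $w$, as an equality of polynomials.

**Lemma 2.** *There is $c\in\mathbb ZS_r$ such that, over every field,*
$$c\cdot\iota^{\otimes6}(\Theta)=\iota^{\otimes6}(\partial\Theta\otimes1^{\otimes4})\qquad\text{for all }\Theta\in(\operatorname{End}E)^{\otimes6}.$$

*Proof.* Put $\kappa=1-\sum_{i<d}(i\;d)$. The antisymmetrizer of $S_d$ is $\kappa$ times that of $S_{d-1}$. Hence $\kappa(\varepsilon_j\otimes e_l)=\delta_{jl}\varepsilon$.

Interchanging the two groups of $d-1$ positions takes $\iota(u)\otimes\iota(u')$ to
$$\sum_{j,l}\varepsilon_l\otimes ue_j\otimes\varepsilon_j\otimes u'e_l .$$
Applying $\kappa$ to the last $d$ positions then gives $\iota(uu')\otimes\iota(1)$. So the operation $u\otimes u'\mapsto uu'\otimes1$ is realized by an element of the integral group ring. Permutations of the six factors are realized by permutations of blocks. Each term of the map $\Theta\mapsto\partial\Theta\otimes 1^{\otimes4}$ is, up to sign, a composite of these operations. $\square$

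Divide $\{1,\dots,r\}$ into six consecutive blocks of size $d$. Let $A\in\mathbb ZS_r$ be the product of the six block antisymmetrizers. Its image on $E^{\otimes r}$ is the line spanned by $\varepsilon^{\otimes6}$. Let $Y\cong(S_{d-1})^6$ be the group permuting the first $d-1$ positions of each block. Define
$$\mathcal K=\big\{f\in F^{\otimes r}:\ f^\tau\equiv_df\text{ for all }\tau\in Y,\quad c\,f(x)\,A=0\text{ for all tuples }x\text{ in }M_d(K)\big\}.$$
Here $f(x)$ is an operator on $E^{\otimes r}$. The space $\mathcal K$ is closed under word substitutions.

Let $f_m\in F_{\mathbb Z}^{\otimes r}$ be obtained from $\Theta_m$ by inserting $d-1$ factors $1$ before each of its six factors. By Lemmas 1 and 2,
$$f_m^\tau=f_m\quad(\tau\in Y),\qquad c\,f_m(x)\,A=0\quad\text{for $d\times d$ matrices over any field}. \tag{4}$$
In particular, $f_m$ reduces to an element of $\mathcal K$.

**Proposition 3.** *Let $N<2m$. Then $f_m$ is not a $K$-linear combination of images, under word substitutions, of elements of $\mathcal K$ that involve only $x_1,\dots,x_N$.*

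*Proof.* **Step 1: a map $\mathcal K\to G$.** Let $f\in\mathcal K$. Its image in $R^{\otimes r}$ is $Y$-invariant. Over an infinite field, symmetric tensors are spanned by tensor powers. So this image is a linear combination of tensors
$$\bigotimes_{i=1}^6\big(w_i^{\otimes(d-1)}\otimes u_i\big),\qquad w_i,u_i\in R,$$
where $w_i,u_i$ involve only variables occurring in $f$.

Let $\Theta_f$ be the same linear combination of the tensors $\bigotimes_i(u_i\operatorname{adj}w_i)$. Their factors lie in $T$. By (3),
$$f(x)\varepsilon^{\otimes6}=\iota^{\otimes6}(\Theta_f(x)).$$
Thus the function $x\mapsto\Theta_f(x)$ is determined by $f$. Consequently
$$\Phi(f)=\gamma(\varphi(\Theta_f))$$
is a well-defined linear map $\mathcal K\to G$. It commutes with word substitutions, and $\Phi(f_m)=q_m$.

By Lemma 2, $\partial\Theta_f(x)=0$. Substituting any generic matrix $x_j$ for $y$ shows that $[\varphi(\Theta_f),x_j]$ lies in the ideal of $T$ generated by the elements $[[u,v],w]$. This ideal is killed by $\gamma$. Hence $\Phi(f)$ commutes with every $x_j$.

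**Step 2: a functional on $G$.** For a word $w$, put $\nu(w)=1$ if $p>2$ and $\nu(w)=1+\theta(w)$ if $p=2$. Then $\nu(w)^2=1$. By (2), $p$-th powers of words are central, and
$$(uv)^p=\Big(1+\tbinom p2\theta(v)\theta(u)\Big)u^pv^p .$$
It follows that $w\mapsto\nu(w)w^p$ is multiplicative and has central values.

For $z\in G$, define $\chi(z)\in K$ as follows. Take the coefficient in $\Lambda_0$ of $x_1^p\cdots x_{2m}^p$ in $z$, multiply it by $\prod_{j\le 2m}\nu(x_j)$, and take the coefficient of $\theta_1\cdots\theta_{2m}$. In $G$ we have $q_m=\theta_1\cdots\theta_{2m}x_1^p\cdots x_{2m}^p$, so
$$\chi(\Phi(f_m))=1 .$$

**Step 3: the functional kills images of elements in $N$ variables.** Suppose $f\in\mathcal K$ involves only $x_1,\dots,x_N$. Write $\Phi(f)=\sum_u\omega_uu$, where $u$ runs over basis monomials in $x_1,\dots,x_N$ and $\omega_u$ involves only $\theta_1,\dots,\theta_N$. Commuting with $x_{N+1}$ gives $\omega_u\theta(u)=0$ for all $u$.

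Let $s:x_i\mapsto w_i$ be a word substitution. The term $\omega_uu$ can contribute to $\chi(s\Phi(f))$ only if $s(u)$ has the multidegree of $x_1^p\cdots x_{2m}^p$. Assume that it does.

If $\theta(u)\ne0$, then $\omega_u$ is divisible by $\theta(u)$ in $\Lambda$. Since $s(\theta(u))=\theta(s(u))=0$, we get $s(\omega_u)=0$.

If $\theta(u)=0$, then $u=\prod_{i\in I}x_i^p$ for some $I\subseteq\{1,\dots,N\}$. The words $w_i$, $i\in I$, together contain each of $x_1,\dots,x_{2m}$ exactly once. By Step 2,
$$s(u)=\prod_{i\in I}\nu(w_i)\cdot\prod_{j\le2m}\nu(x_j)\cdot x_1^p\cdots x_{2m}^p .$$
The contribution is therefore the coefficient of $\theta_1\cdots\theta_{2m}$ in $s(\omega_u)\prod_{i\in I}\nu(w_i)$. This element lies in the subalgebra generated by the $N$ linear forms $\theta(w_1),\dots,\theta(w_N)$. It has no component of degree $2m>N$.

Hence $\chi(\Phi(s(f)))=0$, and the proposition follows. $\square$

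## 3. Rewriting the equations as vanishing conditions

Put $e_W=rd+1$ and $e_U=(r+1)e_W$. A *core representation of type $(\alpha,\delta,\beta)$* consists of:

- an $\alpha\times\delta$ matrix $a$, a $\delta\times\beta$ matrix $b$, and $\delta\times\delta$ matrices $x_1,x_2,\dots$;
- rows $\xi_1,\dots,\xi_{2r}$ of length $\alpha$;
- columns $\eta_1,\dots,\eta_r$ of height $\beta$, and columns $\eta_{r+1},\dots,\eta_{2r}$ of height $\alpha$.

Its *cost* is $|\alpha,\delta,\beta|=e_U\alpha+\delta+e_W\beta$. For $\pi\in S_{2r}$, define a scalar function of core representations by
$$\langle\pi,u_1\otimes\cdots\otimes u_r\rangle=\prod_{s\le r}\big(\xi_{\pi(s)}\,a\,u_s\,b\,\eta_s\big)\prod_{s>r}\big(\xi_{\pi(s)}\eta_s\big),$$
and extend linearly to $\langle\pi,f\rangle$.

A *system* has a finite set $\Omega$, an unknown tensor $f_\omega$ and a fixed permutation $\pi_\omega\in S_{2r}$ for each $\omega\in\Omega$, and finitely many conditions
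$$\sum_{\omega}\lambda_{j\omega}\langle\pi_\omega,f_\omega\rangle=0\quad\text{on all core representations of cost at most }k_j. \tag{5}$$
The $\lambda_{j\omega}$ are integers, and the positive integer $k_j$ is the *budget* of condition $j$.

A *$K$-solution* has $f_\omega\in F^{\otimes r}$ and satisfies (5) over $K$. An *integral solution* has $f_\omega\in F_{\mathbb Z}^{\otimes r}$ and satisfies (5) over $\mathbb C$.

Let $S_r\le S_{2r}$ permute the first $r$ indices, and let $S'$ be the group permuting the last $r$.

**Lemma 4.** *For each $D$-functional $\mu$ there are core representations over $K$ with the following values, for all $f$.*

- **(a)** *Type $(2r,rD,r)$: $\langle\pi,f\rangle=\mu(f)$ for one prescribed $\pi$, and $\langle\pi,f\rangle=0$ for all other $\pi$.*
- **(b)** *Type $(1,rD,r)$: $\langle\pi,f\rangle=\mu(f)$ for all $\pi$.*
- **(c)** *Type $(r,rD,1)$: for $\tau\in S_r$ and $\rho\in S'$, the value $\langle\tau\rho,f^\tau\rangle$ is $\mu(f)$ if $\rho=1$, and $0$ otherwise.*

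*Proof.* In the notation of (1), let $F$ act by $h_1\oplus\cdots\oplus h_r$. Extend $v_s$ and $w_s$ by zeros outside the $s$-th block. Then $v_suw_t=0$ for $s\ne t$ and all $u\in F$.

(a) Let $a$ have rows $v_1,\dots,v_r,0,\dots,0$, and let $b$ have columns $w_1,\dots,w_r$. For every $s$, let $\xi_{\pi(s)}$ and $\eta_s$ be the $s$-th unit row and column.

(b) Take $a=\sum v_s$. Keep $b,\eta_1,\dots,\eta_r$ as in (a). The remaining vectors are scalars; set them equal to $1$.

(c) Let $a$ have rows $v_1,\dots,v_r$, and take $b=\sum w_s$. For $s\le r$, let $\eta_s=1$, let $\xi_s=\xi_{r+s}$ be the $s$-th unit row, and let $\eta_{r+s}$ be the $s$-th unit column. $\square$

**Proposition 5.** *There is a system, depending only on $p$, with a distinguished unknown such that:*

1. *in every $K$-solution, the distinguished unknown belongs to $\mathcal K$;*
2. *for every $m$, some integral solution has distinguished unknown $f_m$.*

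*Proof.* Write $c=\sum c_\sigma\sigma$ and $A=\sum A_\tau\tau$. The unknowns are $f_{\pi,\tau}$ for $\pi\in S_{2r}$ and $\tau\in S_r$. The permutation attached to $f_{\pi,\tau}$ is $\pi$. The distinguished unknown is $f_{1,1}$. We require the following expressions to vanish:
$$\begin{array}{lll}
\text{(L)}&\langle\pi,f_{\pi,\tau}\rangle-\langle1,f_{1,\tau}\rangle\quad(\pi\in S_{2r},\ \tau\in S_r),&\text{budget }|1,rd,r|;\\[4pt]
\text{(S)}&\langle1,f_{1,\tau}\rangle-\langle1,f_{1,1}\rangle\quad(\tau\in Y),&\text{budget }|1,rd,r|;\\[4pt]
\text{(R)}&\sum_{\rho\in S'}\operatorname{sgn}(\rho)\big(\langle\tau\rho,f_{\tau\rho,\tau}\rangle-\langle\rho,f_{\rho,1}\rangle\big)\quad(\tau\in S_r),&\text{budget }|r,rd,1|;\\[4pt]
\text{(E)}&\sum_{\sigma,\tau\in S_r}\sum_{\rho\in S'}c_\sigma A_\tau\operatorname{sgn}(\rho)\langle\sigma\tau\rho,f_{\sigma\tau\rho,\tau}\rangle,&\text{budget }|r,d,d|.
\end{array}$$

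Put $\Delta=\det(\xi_i\eta_j)_{i,j>r}$. It vanishes when $\alpha<r$. If $f_{\pi,\tau}=f^\tau$ for all $\pi,\tau$, then (E) equals
$$\Delta\cdot(\xi_1a\otimes\cdots\otimes\xi_ra)\ c\,f(x)\,A\ (b\eta_1\otimes\cdots\otimes b\eta_r). \tag{6}$$

*Proof of 1.* Take a $K$-solution and put $f=f_{1,1}$. Condition (L) and Lemma 4(b) give $f_{\pi,\tau}\equiv_df_{1,\tau}$. Condition (R) and Lemma 4(c) give $f_{\tau,\tau}\equiv_df^\tau$. Hence $f_{\pi,\tau}\equiv_df^\tau$ for all $\pi,\tau$. Now (S) gives $f^\tau\equiv_df$ for $\tau\in Y$.

Moreover, (6) vanishes in type $(r,d,d)$. In that type we may take $\Delta=1$, while the rows $\xi_sa$ and columns $b\eta_s$ for $s\le r$ are arbitrary. Thus $c\,f(x)\,A=0$, and $f\in\mathcal K$.

*Proof of 2.* Put $f_{\pi,\tau}=f_m^\tau$.

- Condition (S) holds by (4).
- The budget of (L) is $2e_U-1$, which forces $\alpha\le1$. Then $\langle\pi,f\rangle$ does not depend on $\pi$, so (L) holds.
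- Expression (R) has the factor $\Delta$, so assume $\alpha\ge r$. Its budget $re_U+2e_W-1$ then forces $\beta\le1$. The function $\langle\tau\rho,f^\tau\rangle$ differs from $\langle\rho,f\rangle$ only by a permutation of $\eta_1,\dots,\eta_r$. These are now scalars, so (R) holds.
- Because of $\Delta$ and $A$, expression (6) vanishes unless $\alpha\ge r$, $\delta\ge d$ and $\beta\ge d$. The budget leaves only type $(r,d,d)$, where (4) applies. So (E) holds. $\square$

## 4. Encoding a system as a single condition

### 4.1. Networks

A *network* is a quiver with a base vertex $*$, three vertices $U,V,W$ forming the *core*, and finitely many *plain* vertices. Its arrows are $a:U\to V$, $b:V\to W$, loops $x_1,x_2,\dots$ at $V$, and finitely many further arrows called *wires*. We require the following.

- There are $2r$ wires entering $U$, numbered $1,\dots,2r$.
- There are $r$ wires leaving $W$, numbered $1,\dots,r$, and $r$ wires leaving $U$, numbered $r+1,\dots,2r$. No other wires meet the core.
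- Each plain vertex $v$ has $m_v\ge1$ numbered incoming wires and $m_v$ numbered outgoing wires. It also has a positive integer *weight* $e_v$.
- No wire goes from $*$ to $*$.

The weights of $U,V,W$ are $e_U,1,e_W$.

Paths are composed from left to right, so an arrow $v\to w$ is represented by a $\dim v\times\dim w$ matrix. A representation is *framed* if $\dim *=1$. Its *cost* is $\sum_{v\ne*}e_v\dim v$.

The *cells* are the core and the individual plain vertices. A *configuration* chooses, at every cell, a bijection joining incoming to outgoing wires. We write these bijections as $\pi\in S_{2r}$ at the core and $\sigma_v\in S_{m_v}$ at a plain vertex $v$. Outgoing wire $s$ is joined to incoming wire $\pi(s)$, respectively $\sigma_v(s)$.

A configuration splits the wires into chains from $*$ to $*$ and closed circuits avoiding $*$. Call it *open* if there are no such circuits. Put
$$\mathcal P=\bigoplus_{\text{open configurations}}F^{\otimes r},$$
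and define $\mathcal P_{\mathbb Z}$ in the same way using $F_{\mathbb Z}$.

An open configuration and a tensor of words $u_1\otimes\cdots\otimes u_r$ determine a collection of paths from $*$ to $*$: insert $au_sb$ before outgoing core wire $s$, for $s\le r$. We call these paths *strands*. In a framed representation each strand is a scalar, and the *value* of this basis element is the product of these scalars. Thus elements of $\mathcal P$ define functions on framed representations.

These functions are linear in each wire. To test vanishing, we may therefore take each wire to be a column at its source times a row at its target, with ends at $*$ equal to $1$. These vectors can be chosen independently at different cells. The value of a configuration with coefficient $f$ is then
$$\langle\pi,f\rangle\prod_{v\text{ plain}}\langle\sigma_v\rangle,\qquad \langle\sigma_v\rangle=\prod_{s=1}^{m_v}\xi_{v,\sigma_v(s)}\,\eta_{v,s}, \tag{7}$$
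where $\xi_{v,s}$ and $\eta_{v,s}$ are the rows and columns at $v$. We use four elementary facts.

- **(P1)** If $\dim v=m_v$, we can make $\langle\sigma\rangle=1$ for one prescribed $\sigma$ and $0$ for all others. Use distinct unit vectors.
- **(P2)** Suppose $\dim v=m_v-1\ge1$, and let $t$ be a transposition. We can make $\langle\sigma\rangle=\langle\sigma t\rangle=1$ for a prescribed $\sigma$, with all other values $0$. Use unit vectors with exactly one repetition.
- **(P3)** If $\dim v<m_v$, the determinant $\sum_\sigma\operatorname{sgn}(\sigma)\langle\sigma\rangle$ is zero.
- **(P4)** If $\dim v=1$, then $\langle\sigma\rangle$ does not depend on $\sigma$.

**Proposition 6.** *For every system there are a network, an integer $k\ge 1$ and a map $\Psi:\mathcal P\to(F^{\otimes r})^\Omega$ with the properties below. They do not depend on $K$, and each component of $\Psi$ is a sum of coordinates.*

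1. *If $g\in\mathcal P$ vanishes on all framed representations over $K$ of cost at most $k$, then $\Psi(g)$ is a $K$-solution.*
2. *Every integral solution equals $\Psi(g)$ for some $g\in\mathcal P_{\mathbb Z}$ that vanishes on all framed representations over $\mathbb C$ of cost at most $k$.*

The proof occupies the rest of this section.

### 4.2. Reduction to coefficients 0 and 1

Let $D'=\max k_j$ and $L=\max|\lambda_{j\omega}|$. Replace $f_\omega$ by unknowns $f_{\omega,0},\dots,f_{\omega,2L}$, all with permutation $\pi_\omega$. Add the conditions
$$\langle\pi_\omega,f_{\omega,i}\rangle+\langle\pi_\omega,f_{\omega,i+1}\rangle=0,\qquad\text{with budget }|2r,rD',r| .$$
In each old condition, replace $\lambda_{j\omega}f_\omega$ by a sum of $|\lambda_{j\omega}|$ distinct unknowns $f_{\omega,i}$ for which $(-1)^i$ is the sign of $\lambda_{j\omega}$.

By Lemma 4(a), a new $K$-solution has $f_{\omega,i}\equiv_{D'}(-1)^if_{\omega,0}$. The old conditions involve only representations with $\delta\le D'$, so $(f_{\omega,0})$ solves the old system. Conversely, an old integral solution extends by $f_{\omega,i}=(-1)^if_\omega$.

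We may therefore assume that all $\lambda_{j\omega}\in\{0,1\}$.

### 4.3. Construction of the network

Start with the core. For each condition $j$, add a plain vertex with $m_v=2$, called *switch $j$*. For every wire entering or leaving the core or a switch, put a new vertex at the other end of that wire. Call these new vertices *ports*.

A *setting* is a choice of bijections at the core and at all switches. Let $\mathcal L=\Omega\times\{0,1\}$. Assign a setting to each label in $\mathcal L$:

- The label $(\omega,0)$ has $\pi_\omega$ at the core and the identity at every switch.
- The label $(\omega,1)$ has $\pi_\omega$ at the core. At switch $j$ it has the transposition if $\lambda_{j\omega}=1$, and the identity otherwise.

For each $\zeta\in\mathcal L$, list all ports in an order
$$v_1,v_1',v_2,v_2',\dots,v_M,v_M' \tag{8}$$
such that setting $\zeta$ joins the wire from $v_i$ to the wire to $v_i'$. Now add the following.

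1. A vertex $o$, with a wire from $o$ to every port, and a vertex $y_\zeta$ for each $\zeta\in\mathcal L$.
2. A *selector* vertex. It has one incoming wire from each $y_\zeta$, one outgoing wire to $o$, and $|\mathcal L|-1$ outgoing wires to $*$.
3. For each $\zeta$ and each pair of consecutive ports $v,v'$ in its list (8), a *gate* vertex. It has incoming wires from $v$ and $*$, and outgoing wires to $v'$ and $y_\zeta$.

The ports, $o$ and the $y_\zeta$ are the *control vertices*. Add wires from or to $*$ so that each control vertex has equally many incoming and outgoing wires. All vertices outside the core, other than $*$, are plain. Number the wires at each of them.

A *state* is a choice of bijections at all non-control cells: the core, switches, selector and gates. A configuration is then a pair $(S,\sigma)$, where $S$ is a state and $\sigma\in\prod_{v\text{ control}}S_{m_v}$.

A state defines a directed graph on the control vertices. It has an edge $v\to v'$ when a wire goes directly from $v$ to $v'$, or when the state joins a wire from $v$ to a wire to $v'$. The selector contributes exactly one edge $y_\zeta\to o$, and we say that the state *selects* $\zeta$. A gate for $(\zeta,v,v')$ contributes either $v\to v'$ or $v\to y_\zeta$. Call the state *acyclic* if its graph has no directed cycle.

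**Lemma 7.**

- **(a)** *A state $S$ is acyclic if and only if $(S,\sigma)$ is open for every $\sigma$.*
- **(b)** *An acyclic state that selects $\zeta$ has setting $\zeta$.*
- **(c)** *For every $\zeta$, some acyclic state $S_\zeta$ selects $\zeta$.*

*Proof.* (a) No wire joins two non-control cells. So a closed circuit gives a closed directed walk in the graph of $S$. Conversely, a simple directed cycle uses one incoming and one outgoing wire at each of its control vertices. Choosing $\sigma$ to join these pairs produces a closed circuit.

(b) The graph contains $y_\zeta\to o\to v$ for every port $v$. So no gate of $\zeta$ can contribute $v\to y_\zeta$. Hence the graph contains all edges between consecutive ports in the list (8) for $\zeta$. If the state joins $v_i$ to $v'_l$, acyclicity forces $l\ge i$. Since $i\mapsto l$ is a permutation, it is the identity.

(c) Take setting $\zeta$ and select $\zeta$. Let the gates of $\zeta$ contribute their edges $v\to v'$. Let the gates of every $\zeta'\ne\zeta$ contribute their edges $v\to y_{\zeta'}$. Every edge then goes forward in the following order: $y_\zeta$, then $o$, then the list (8), then the remaining $y_{\zeta'}$. $\square$

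It remains to choose the weights. Put $D=\max k_j$ and $B=2D+1$. Give switch $j$ weight $B-k_j$. Give the selector and each gate weight $B+1$. Write $\sum'$ for a sum over switches, selector and gates. Give each control vertex the weight
$$H=|2r,rD,r|+{\sum}'e_vm_v ,$$
and put
$$k=H\sum_{v\text{ control}}m_v+{\sum}'e_v+B .$$

Write $g(S,\sigma)$ for the coordinates of $g\in\mathcal P$, with $g(S,\sigma)=0$ when $(S,\sigma)$ is not open. Define
$$\Psi(g)_\omega=\sum_{S\text{ acyclic, selecting }(\omega,1)}g(S,1).$$

### 4.4. Proof of Proposition 6(1)

Suppose $g$ vanishes at cost at most $k$.

Fix a control vertex $v$ with $m_v\ge2$. Give it dimension $m_v-1$, give every other plain vertex $w$ dimension $m_w$, and give the core type $(2r,rD,r)$. By the choice of $H$, the cost is $H\sum_{w\text{ control}}m_w\le k$.

Apply (P2) at $v$, (P1) at the other plain vertices, and Lemma 4(a) at the core. By (7),
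$$g(S,\sigma)+g(S,\sigma t)\equiv_D0$$
for all $S,\sigma$ and all transpositions $t\in S_{m_v}$. As $v$ was arbitrary, $g(S,\sigma)\equiv_D\operatorname{sgn}(\sigma)g(S,1)$ for all $\sigma$. If $S$ is not acyclic, some $(S,\sigma)$ is not open, by Lemma 7(a). Therefore
$$g(S,1)\equiv_D0\quad\text{unless $S$ is acyclic}. \tag{9}$$

Now fix $j$ and a core representation of cost at most $k_j$. Give each control vertex $v$ dimension $m_v$, give switch $j$ dimension $2$, and give all other plain vertices dimension $1$. The total cost is at most $k$.

Use (P1) to pick out the identity at each control vertex and the transposition at switch $j$. At the remaining plain vertices take all scalars equal to $1$. We obtain
$$\sum_S\langle\pi(S),g(S,1)\rangle=0 ,$$
where $S$ runs over the states with the transposition at switch $j$, and $\pi(S)$ is the core permutation of $S$.

Since $\delta\le k_j\le D$, relation (9) removes the states that are not acyclic. By Lemma 7(b), the remaining states are exactly the acyclic states selecting some $(\omega,1)$ with $\lambda_{j\omega}=1$. Hence
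$$\sum_\omega\lambda_{j\omega}\langle\pi_\omega,\Psi(g)_\omega\rangle=0 .\qquad\square$$

### 4.5. Proof of Proposition 6(2)

Given an integral solution $(f_\omega)$, put
$$g(S_{(\omega,1)},\sigma)=\operatorname{sgn}(\sigma)f_\omega,\qquad g(S_{(\omega,0)},\sigma)=-\operatorname{sgn}(\sigma)f_\omega ,$$
and let all other coordinates be zero. The states $S_\zeta$ are distinct, because they select different labels. By Lemma 7(a), $g\in\mathcal P_{\mathbb Z}$. Also $\Psi(g)=(f_\omega)$.

Evaluate $g$ by (7) in a framed representation of cost at most $k$. By (P3), the value is zero unless $\dim v\ge m_v$ at every control vertex. It is also zero unless all other plain vertices have positive dimension.

These requirements use up all of $k$ except $B$. So the selector and the gates have dimension $1$. Every switch has weight greater than $B/2$, so only two cases remain.

*All switches have dimension $1$.* By (P4), the contributions of $S_{(\omega,1)}$ and $S_{(\omega,0)}$ cancel.

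*One switch $j$ has dimension $2$, and the others have dimension $1$.* Then the core has cost at most $B-(B-k_j)=k_j$. By (P4), the value of $g$ is a scalar multiple of
$$\big(\langle t\rangle-\langle1\rangle\big)\sum_\omega\lambda_{j\omega}\langle\pi_\omega,f_\omega\rangle ,$$
where $t$ is the transposition at switch $j$. This is zero by (5). $\square$

## 5. From networks to identities of $M_n$

Fix the network and the integer $k$ that Proposition 6 associates with the system of Proposition 5. They depend only on $p$. Put
$$n_0(p)=2k+1,$$
and let $n\ge n_0(p)$. Give $*$ the weight $e_*=n-k\ge 2$.

Form a quiver $Q$ by replacing each vertex $v$ with a directed chain of $e_v$ vertices. Arrows into $v$ now enter the first vertex of its chain, and arrows out of $v$ leave the last. The vertex $V$, which carries the loops, is unchanged.

Let $\mathcal P^\sharp$ be the subspace of the path algebra $KQ$ spanned by the paths that go from the first to the last vertex of the chain of $*$ and use every wire exactly once. Such a path traverses, in some order, the strands of a basis element of $\mathcal P$. Forgetting the order gives a linear map
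$$\mathcal P^\sharp\to\mathcal P,\qquad g\mapsto g^\flat .$$
This map is defined and surjective over $\mathbb Z$. It commutes with word substitutions, which act on the loops.

**Lemma 8.** *Over any field, $g\in\mathcal P^\sharp$ vanishes in all representations of $Q$ of total dimension at most $n$ if and only if $g^\flat$ vanishes in all framed representations of cost at most $k$.*

*Proof.* A framed representation of cost at most $k$ gives a representation of $Q$ of total dimension at most $n$, with identity matrices along the chains. The value of $g$ in it is the value of $g^\flat$.

Conversely, take a representation of $Q$ of total dimension at most $n$. Let $z_v$ be the product along the chain of $v$, and let $\alpha_v$ be its rank. Then $\sum_ve_v\alpha_v\le n$. Since $2e_*>n$, we have $\alpha_*\le1$. If $\alpha_*=0$, then $g$ vanishes.

If $\alpha_*=1$, factor each $z_v=z_v'z_v''$ through dimension $\alpha_v$. Replace the matrix $h$ of each network arrow $v\to w$ by $z_v''hz_w'$. This gives a framed representation of cost at most $n-e_*=k$. The value of $g$ is $z_*$ times the value of $g^\flat$ in this framed representation. $\square$

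The next lemma removes the vertex idempotents.

**Lemma 9.** *Let $Q$ be a quiver with finitely many vertices. Suppose that $g\in\mathbb ZQ$ vanishes in all complex representations of total dimension at most $n$. Then its image in $KQ$ is a $K$-linear combination of values in $KQ$ of identities of the ring $M_n(\mathbb Z)$.*

*Proof.* We may discard the arrows that do not occur in $g$. By scaling the arrows, we may also assume that all paths in $g$ have the same length $\ell$.

Introduce an indeterminate $c_v$ for each vertex, and put
$$\mathcal O=\mathbb Z\big[c_v,\ (c_v-c_w)^{-1}:v\ne w\big],\qquad h(t)=\prod_v(t-c_v).$$
Take noncommuting variables $t$ and $y_e$, one $y_e$ for each arrow $e$. Let $P$ be the $\mathcal O$-module of polynomials in these variables of total degree $\ell$ in the $y_e$. It is a module over $\mathcal O[t_0,\dots,t_\ell]$, where $t_i$ inserts a factor $t$ in the $i$-th gap of the word in the $y_e$, counting the two ends as gaps.

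Let $\Sigma\subseteq\mathcal O[t_0,\dots,t_\ell]$ be the Noetherian ring of symmetric polynomials. Let $\mathfrak a\subseteq\Sigma$ be the ideal generated by the elementary symmetric functions of positive degree in $h(t_0),\dots,h(t_\ell)$. Then
$$h(t_i)^{\ell+1}\in\mathfrak a\,\mathcal O[t_0,\dots,t_\ell]\quad\text{for all }i. \tag{10}$$

**Step 1: evaluation is $\Sigma$-linear.** Evaluate $P$ at $t=\operatorname{diag}(z_1,\dots,z_n)$, with indeterminates $z_s$, and at generic $n\times n$ matrices $y_e$. Fix an entry $(i,j)$ and a monomial $\mathbf m$ of degree $\ell$ in the entries of the $y_e$.

Every index sequence $i=i_0,i_1,\dots,i_\ell=j$ contributing to $\mathbf m$ has the same underlying multiset $I$. This multiset consists of $i$ and the column indices of the factors of $\mathbf m$. So the coefficient of $\mathbf m$ in entry $(i,j)$ lies in
$$M_{i,j,\mathbf m}=\mathcal O[z_s:s\in I].$$
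Let $\Sigma$ act on this ring by evaluation at the multiset $(z_s)_{s\in I}$. The ring is a quotient of $\mathcal O[t_0,\dots,t_\ell]$, so it is a finitely generated $\Sigma$-module. Collecting all coefficients gives a $\Sigma$-linear map
$$\operatorname{ev}:P\to M=\bigoplus_{i,j,\mathbf m}M_{i,j,\mathbf m}$$
into a finitely generated $\Sigma$-module.

Diagonalizable matrices are dense over the algebraic closure of the fraction field of $\mathcal O$. Hence every element of $\ker(\operatorname{ev})$ vanishes on generic matrices. Since $\mathcal O$ is flat over $\mathbb Z$, such an element is an $\mathcal O$-linear combination of identities of $M_n(\mathbb Z)$.

**Step 2: approximate identities.** For $N\ge1$, use the Chinese remainder theorem to choose $E_v(t)\in\mathcal O[t]$ with
$$E_v(t)\equiv\delta_{vw}\pmod{(t-c_w)^N}\quad\text{for all }w .$$
Define $g_N\in P$ by replacing each path $e_1\cdots e_\ell$ in $g$, with successive vertices $v_0,\dots,v_\ell$, by
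$$E_{v_0}(t)\,y_{e_1}E_{v_1}(t)\cdots y_{e_\ell}E_{v_\ell}(t).$$

The ring $\mathcal O[z_1,\dots,z_n]/(h(z_1)^N,\dots,h(z_n)^N)$ is a product of rings indexed by the assignments of a vertex to each of $1,\dots,n$. In each factor, the matrices $E_v(t)$ are the corresponding diagonal idempotents. There $g_N$ evaluates to the value of $g$ in a generic representation of total dimension $n$. That value is zero, because its entries are integer polynomials vanishing on all complex points.

So each coefficient of $\operatorname{ev}(g_N)$ lies in the ideal generated by the $h(z_s)^N$. Only indices $s\in I$ are needed, as we see by specializing the other $z_s$ to a root of $h$. Taking $N=(\ell+1)N'$ and using (10), we get
$$\operatorname{ev}(g_N)\in\mathfrak a^{N'}M .$$

**Step 3: correction.** By the Artin–Rees lemma,
$$\operatorname{ev}(P)\cap\mathfrak a^{N'}M\subseteq\mathfrak a\operatorname{ev}(P)$$
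for large $N'$. Hence $g_N-g'\in\ker(\operatorname{ev})$ for some $g'\in\mathfrak aP$.

Evaluate in $\mathcal OQ$ at $y_e=e$ and $t=\sum_vc_v1_v$, where $1_v$ are the vertex idempotents. Then $g_N$ becomes $g$. Also $g'$ becomes $0$, because $h(t)=0$. So $g$ is an $\mathcal O$-linear combination of values of identities of $M_n(\mathbb Z)$. Finally, specialize the $c_v$ to distinct elements of $K$. $\square$

## 6. Proof of Theorem B

For $g\in\mathcal P^\sharp$, let $\Pi(g)\in F^{\otimes r}$ be the distinguished component of $\Psi(g^\flat)$. The map $\Pi$ is linear, commutes with word substitutions, and introduces no new variables $x_i$. Propositions 5 and 6 and Lemmas 8 and 9 give two facts.

- **(I)** If $g\in\mathcal P^\sharp$ vanishes in all representations of $Q$ over $K$ of total dimension at most $n$, then $\Pi(g)\in\mathcal K$.
- **(II)** For each $m$ there is $g_m\in\mathcal P^\sharp$ with $\Pi(g_m)=f_m$ that is a $K$-linear combination of values in $KQ$ of identities of $M_n(\mathbb Z)$.

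Suppose that a finite set $\mathcal C$ of central polynomials of $M_n(K)$ generates a $T$-space containing the reductions of all identities of $M_n(\mathbb Z)$. Let $D_0$ bound the degrees of the elements of $\mathcal C$, put $N=rD_0$, and choose $m$ with $2m>N$.

By (II), $g_m$ is a linear combination of values of elements of $\mathcal C$ in $KQ$. Expand the arguments as linear combinations of paths. This writes $g_m$ as a linear combination of elements $h(p_1,\dots,p_s)$, where the $p_i$ are paths, possibly trivial, and $h$ is a multihomogeneous partial linearization of an element of $\mathcal C$. We list only variables that occur in $h$, so $s\le D_0$. Since $K$ is infinite, each $h$ is a central polynomial of $M_n(K)$.

Let $\operatorname{pr}:KQ\to\mathcal P^\sharp$ be the projection with respect to the basis of paths. It commutes with word substitutions, and $g_m$ is a linear combination of the elements $\operatorname{pr}h(p_1,\dots,p_s)$.

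Consider one of these elements that is nonzero. Each $p_i$ is then a subpath of a path in $\mathcal P^\sharp$. Such a path uses the arrow $b$ exactly $r$ times, so $p_i$ has at most $r$ maximal nonempty runs of loops. Replace every such run, in every $p_i$, by its own variable among $x_1,\dots,x_N$. Call the resulting paths $p_i'$, and put
$$g'=\operatorname{pr}h(p_1',\dots,p_s').$$
Then $g'$ involves only $x_1,\dots,x_N$, and a word substitution takes it to $\operatorname{pr}h(p_1,\dots,p_s)$.

We check that (I) applies to $g'$. Every representation of total dimension at most $n$ is a direct summand of one of total dimension $n$. So $h(p_1',\dots,p_s')$ acts in it as a scalar. The first and last vertices of the chain of $*$ are distinct, so the component of $h(p_1',\dots,p_s')$ between them acts as zero. Scaling the wires independently, and using that $K$ is infinite, we see that the part of this component linear in every wire also acts as zero. That part is $g'$. Hence $\Pi(g')\in\mathcal K$.

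Applying $\Pi$, we find that $f_m$ is a linear combination of images, under word substitutions, of elements of $\mathcal K$ involving only $x_1,\dots,x_N$. This contradicts Proposition 3. Theorems B and A follow. $\blacksquare$
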